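\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\lD}{\underline{D}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\rect}{\mathrm{rect}}
\newcommand{\pu}{\mathrm{pu}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\collar}{\mathsf{Collar}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\side}{side}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Detecting 1-rectifiable measures in metric spaces}
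\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a pointwise test that separates the 1-rectifiable part of a \emph{locally finite Borel measure} on a \emph{complete separable metric space} from its purely 1-unrectifiable part. Neither the space nor the measure has to be doubling, and the measure may be singular with respect to length. Such tests were known in Euclidean spaces (Badger--Schul) and in Carnot groups (Badger--Li--Zimmerman). Ours combines the lower density with a Jones function built from $p$-th powers of a bilateral flatness coefficient, and it is valid exactly when $p>1$. It rests on a two-sided \emph{traveling salesman theorem} for compact metric spaces, whose necessary half proves a conjecture of G.~C.~David and Schul. We also show that rectifiability can be read off from the masses of clusters of heavy balls, with no reference to flatness.
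\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A measure is rectifiable when countably many Lipschitz images of Euclidean sets account for all of its mass. If the measure is absolutely continuous with respect to Hausdorff measure, there are many ways to recognize this property from local data, and by work of Bate \cite{Bate} some of them operate in every complete metric space. Much less is known about general measures; see \cite{ident}. Badger and Schul \cite{BS1,BS2} characterized the 1-rectifiable Radon measures on $\RR^n$. Naples \cite{Naples} treated pointwise doubling measures on Hilbert space, and Badger, Li, and Zimmerman \cite{BLZ} treated all locally finite measures on Carnot groups. In general metric spaces, there is a characterization for doubling measures with connected support, due to Azzam and Mourgoglou \cite{AM}, and a sufficient condition in terms of packing dimension \cite{BK,Badger26}. In this paper we remove the structural hypotheses on both the space and the measure.

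Throughout, $X$ is a complete separable metric space and $\mu$ is a Borel measure on $X$ that is \emph{locally finite}, meaning that each point has a neighborhood of finite measure. A \emph{fragment} is a Lipschitz image of a compact subset of $\RR$, and a \emph{rectifiable curve} is a Lipschitz image of $[0,1]$. We call $\mu$ \emph{1-rectifiable} if it vanishes outside a countable union of fragments, and \emph{purely 1-unrectifiable} if it vanishes on each fragment. In a quasiconvex space, such as a Carnot group or a Banach space, each fragment lies in a rectifiable curve, so these are the notions studied in \cite{BLZ}. There is a unique splitting $\mu=\mu_\rect+\mu_\pu$ into a 1-rectifiable and a purely 1-unrectifiable measure \cite[Lemma 2.1]{BLZ}. Our main result locates the two summands.

\begin{theorem}\label{t-main}
Let $\mu$ be a locally finite Borel measure on a complete separable metric space $X$, and let $1<p<\infty$. The Borel functions $\lD(\mu,\cdot)$ and $J_p(\mu,\cdot)$ defined below satisfy
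\begin{align}
\mu_\rect&=\mu\res\{x\in X:\lD(\mu,x)>0\text{ and }J_p(\mu,x)<\infty\},\label{e-rect}\\
\mu_\pu&=\mu\res\{x\in X:\lD(\mu,x)=0\text{ or }J_p(\mu,x)=\infty\}.\label{e-pu}
\end{align}
For $0<p\le 1$, these formulas fail for some measure on $X=\RR$.
\end{theorem}

\begin{corollary}
Let $p>1$. Then $\mu$ is 1-rectifiable precisely when $\lD(\mu,\cdot)$ is positive and $J_p(\mu,\cdot)$ is finite $\mu$-almost everywhere.
\end{corollary}

The first function is the \emph{lower 1-density}
\[
\lD(\mu,x)=\liminf_{r\downarrow0}\frac{\mu(B(x,r))}{2r}.
\]
The second is a \emph{density-normalized Jones function}. Fix a system $\Delta$ of dyadic cubes for $\mu$ (see \S\ref{ss-cubes}). If $X$ is doubling, any of the usual systems serves for all measures at once. For $c>0$, put
\begin{equation}\label{e-J}
J_{p,c}(\mu,x)=\sum_{Q\in\Delta}\beta_c(\mu,Q)^p\,\side Q\,\frac{\chi_Q(x)}{\mu(Q)}.
\end{equation}
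The coefficient $\beta_c(\mu,Q)\in[0,1]$ is defined in \S\ref{s-beta}. It is small when there is an almost isometric copy of an interval through $Q$ such that little mass lies away from it, and at least $c$ units of mass per unit radius lie everywhere along it. If $\lD(\mu,x)>0$, let $c(x)$ be the largest of the numbers $1,\frac12,\frac14,\dots$ that is less than $\lD(\mu,x)$, and set $J_p(\mu,x)=J_{p,c(x)}(\mu,x)$. At other points the value is immaterial, and we set $J_p(\mu,x)=0$.

\begin{remark}
Theorem \ref{t-main} also gives new information on Carnot groups. The function $J^*$ of \cite{BLZ} is built from different, one-sided coefficients. It requires a Hebisch--Sikora norm, distances in each layer of the group, and the exponent $2s$, where $s$ is the step. The function $J_p$ can be computed in any bi-Lipschitz equivalent metric, including the Carnot--Carath\'eodory metric, and its exponent does not depend on the group. In fact, Theorems \ref{t-suff} and \ref{t-necc} allow $\beta_c(\mu,Q)^p$ to be replaced by the indicator of the condition $\beta_c(\mu,Q)\ge 1/100$.
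\end{remark}

\begin{remark}
If $X$ is not quasiconvex, the part of $\mu$ carried by rectifiable curves in $X$ may be smaller than $\mu_\rect$. That part is found by running the same test in the length metric; see Proposition \ref{p-curves}.
\end{remark}

The results of \cite{BS2,Naples,BLZ} depend on the Analyst's Traveling Salesman Theorem. This is due to Jones \cite{Jones} and Okikiolu \cite{Ok} in $\RR^n$, to Schul \cite{Schul} in Hilbert space (see also \cite{BM,Krandel}), and to Li \cite{Li} in Carnot groups. In metric spaces, the known necessary and sufficient conditions do not match. They are stated in terms of
\[
\beta^E_\infty(x,r)^2=\frac1r\sup_{y_1,y_2,y_3\in E\cap B(x,r)}\ \min_{\{i,j,l\}=\{1,2,3\}}\big(d(y_i,y_j)+d(y_j,y_l)-d(y_i,y_l)\big).
\]
Hahlomaa \cite{Hah} proved that summability of $(\beta_\infty^E)^2$ over a multiresolution family of balls is sufficient for $E$ to be a Lipschitz image of a subset of $[0,1]$. It is not necessary. David and Schul \cite{DS} proved that every larger power is summable on a \emph{doubling} curve, and conjectured that the doubling hypothesis can be dropped.

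We prove a two-sided theorem. For a compact metric space $E$, let $\ell(E)$ be the infimum of all $L$ such that $E$ is a 1-Lipschitz image of a subset of $[0,L]$. We use two coefficients with values in $[0,1]$, both defined in \S\ref{s-tst}. The number $\xi_E(x,r)$ is a normalized Gromov--Hausdorff type distance from $E\cap B(x,r)$ to $[-r,r]$. Given nested $2^{-k}$-nets $X_k$, the number $\tau_k(x)$ is the relative length gained when the edges from $x\in X_k$ to its neighbors are rerouted through $X_{k+1}$. It depends only on the points of these two nets in $B(x,3\cdot2^{-k})$.

\begin{theorem}[traveling salesman theorem in metric spaces]\label{t-tst}
Let $E$ be a compact metric space with more than one point, and let $k_0$ be the least integer with $2^{-k_0}\le\diam E$. For $k\ge k_0$, let $X_k$ be a $2^{-k}$-net for $E$, with $X_k\subset X_{k+1}$. Given $A\ge20$ and $p>1$, put
\[
\Sigma_\xi=\sum_{k\ge k_0}\sum_{x\in X_k}\xi_E(x,A2^{-k})^p\,2^{-k},\qquad
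\Sigma_\tau=\sum_{k\ge k_0}\sum_{x\in X_k}\tau_k(x)\,2^{-k}.
\]
Then, with constants depending only on $A$ and $p$,
\[
\ell(E)\ \sim\ \Haus^1(E)+\Sigma_\xi\ \sim\ \Sigma_\tau+\Sigma_\xi.
\]
\end{theorem}

The estimate behind the necessary half settles the conjecture stated after \cite[Theorem A]{DS}.

\begin{corollary}\label{c-DS}
Let $\Gamma$ be a rectifiable curve in any metric space, and let $V_k\subset\Gamma$ be $2^{-k}$-separated for each $k\in\ZZ$. For all $A\ge1$ and $q>2$,
\[
\sum_{k\in\ZZ}\sum_{x\in V_k}\beta_\infty^\Gamma(x,A2^{-k})^q\,2^{-k}\lesssim_{A,q}\Haus^1(\Gamma).
\]
\end{corollary}

Two observations drive the proofs. For necessity, a ball in which a curve is not flat forces the quantities $\Haus^1_\delta$ to drop as $\delta$ increases, and these drops telescope. This takes the place of the martingale construction in \cite{Schul,DS}. For sufficiency, positive lower density already supplies sets of finite $\Haus^1$ measure, so only the gaps in those sets remain to be paid for.

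The second observation also leads to a test that uses neither cubes nor flatness. Call an open ball $U(y,t)$ \emph{$c$-heavy} if $\mu(U(y,t))\ge ct$. The \emph{cluster} $C_c(x,r)$ is the union of all chains $U_1,\dots,U_n$ of $c$-heavy balls of radius at most $r$ with $x\in U_1$ and $U_i\cap U_{i+1}\neq\emptyset$. In a length space, it is the component of $x$ in the union of all such balls.

\begin{theorem}\label{t-cluster}
Let $X$ and $\mu$ be as in Theorem \ref{t-main}. For every $c>0$,
\[
\mu_\rect\res\{\lD(\mu,\cdot)>c\}=\mu\res\left\{x:\lD(\mu,x)>c\text{ and }\int_0^1\frac{dr}{\mu(C_c(x,r))}<\infty\right\}.
\]
\end{theorem}

Several ingredients come from earlier work. The normalization in \eqref{e-J} goes back to a conjecture of Jones and to \cite{BS1}, and Lemma \ref{l-localize} is taken from \cite{BS2,BLZ}. Charging errors to the mass in Whitney regions is a device of \cite{BS1}, and paying for connections with such mass is the idea of \cite{AM}. Gromov--Hausdorff flatness coefficients appear in \cite{DT,DS,BHS}; for doubling curves, \cite[Corollary B]{DS} bounds a sum like $\Sigma_\xi$ when $p>2$. Hausdorff measure plus a sum over bilaterally non-flat balls was studied for lower content regular sets in $\RR^n$ in \cite{AS,AV}. The distinction between one bent arc and several arcs, used in \S\ref{ss-flat}, is Okikiolu's \cite{Ok}. Clusters of heavy balls are familiar from statistics \cite{CD}. Our methods are one-dimensional, and the corresponding problem for $m$-rectifiable measures in $\RR^n$, $2\le m\le n-1$, remains open (see \cite{Badger26}).

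Section \ref{s-prelim} contains preliminaries. Theorem \ref{t-tst} and Corollary \ref{c-DS} are proved in \S\ref{s-tst}. We introduce $\beta_c(\mu,Q)$ in \S\ref{s-beta}, prove sufficiency in \S\ref{s-suff} and necessity in \S\ref{s-necc}, and complete the proof of Theorem \ref{t-main} in \S\ref{s-proof}. Theorem \ref{t-cluster} is proved in \S\ref{s-cluster}, which depends only on \S\ref{s-prelim}.

\section{Preliminaries}\label{s-prelim}

\subsection{Conventions}
We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, and $a\sim b$ if $a\lesssim b\lesssim a$. Subscripts list the parameters on which $C$ depends. Closed and open balls are $B(x,r)$ and $U(x,r)$. A set is \emph{$t$-separated} if distinct points in it are at distance at least $t$, and a \emph{$t$-net} is a maximal $t$-separated subset. We use the conventions $0/0=0$, $1/0=\infty$, and $1/\infty=0$.

As usual, $\Haus^1_\delta(E)$ is the infimum of $\sum_i\diam U_i$ over countable covers of $E$ by sets of diameter at most $\delta$, and $\Haus^1=\sup_\delta\Haus^1_\delta$. If $\Gamma$ is connected, $y\in\Gamma$, and $\Gamma\not\subset U(y,t)$, then mapping by a distance function shows that for every $\delta>0$,
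\begin{equation}\label{e-conn}
\Haus^1_\delta(\Gamma\cap B(y,t))\ge t\qquad\text{and}\qquad\Haus^1_\delta(\Gamma)\ge\diam\Gamma.
\end{equation}
If $\sigma$ is a Borel measure of total mass $\|\sigma\|$, $F$ is a nonempty set, and $0<a<b$, then counting overlaps gives
\begin{equation}\label{e-shell}
\sum_{k\in\ZZ}\sigma\big(\{y:a2^{-k}\le\dist(y,F)\le b2^{-k}\}\big)\le\big(1+\log_2(b/a)\big)\|\sigma\|.
\end{equation}

The measure $\mu$ is $\sigma$-finite and inner regular with respect to compact sets, and each compact set has an open neighborhood of finite measure. By exhaustion, $\mu\res R$ is 1-rectifiable as soon as each Borel subset of $R$ of positive measure contains a fragment of positive measure.

\subsection{Lower density and thick sets}
A nonempty compact set $F\subset X$ is \emph{$c$-thick} if there is $t_F>0$ such that
\[
\mu(B(x,t))\ge2ct\quad\text{for all }x\in F\text{ and }0<t\le t_F.
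\]
The following facts are standard; compare \cite[\S2]{BLZ}.

\begin{lemma}\label{l-thick}
The function $\lD(\mu,\cdot)$ is Borel, and the following hold for each $c>0$.
\begin{enumerate}
\item Each Borel subset of $\{\lD(\mu,\cdot)>c\}$ of positive measure contains a $c$-thick set of positive measure.
\item Each $c$-thick set has finite $\Haus^1$ measure.
\item The measure $\mu\res\{\lD(\mu,\cdot)=0\}$ is purely 1-unrectifiable.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $E_{c,n}=\{x:\mu(B(x,t))\ge2ct\text{ for }0<t\le1/n\}$ is closed, because $B(x,t)\supset B(x',t-d(x,x'))$. The set $\{\lD(\mu,\cdot)>c\}$ is the union of the sets $E_{c',n}$ over rational $c'>c$ and $n\ge1$. This proves measurability and, by inner regularity, (1).

For (2), let $W$ be a neighborhood of $F$ of finite measure. For small $t$, a $3t$-net for $F$ has at most $\mu(W)/(2ct)$ points. Hence $\Haus^1_{6t}(F)\le3\mu(W)/c$.

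For (3), let $f$ be a 1-Lipschitz map from a compact subset of $[0,L]$ into $X$. Let $Z$ be the set of points in its image with zero lower density, and let $\eta>0$. The $5r$-covering lemma gives disjoint balls $B(f(s_i),t_i)$ with $t_i\le1$ such that the balls $B(f(s_i),5t_i)$ cover $Z$ and have measure at most $\eta t_i$. Since $|s_i-s_j|>\max\{t_i,t_j\}$ for $i\ne j$, the intervals of length $t_i$ centered at $s_i$ are disjoint. Thus $\mu(Z)\le\eta(L+1)$. Let $\eta\to0$.
\end{proof}

\subsection{Fragments and their gaps}
A compact metric space $E$ is a fragment exactly when $\ell(E)<\infty$. We may regard $E$ as a subset of a Banach space. If $L>\ell(E)$, affine interpolation then gives a 1-Lipschitz map on $[0,L]$ whose image contains $E$. In the other direction, Wa\.zewski's theorem (see \cite{AO}) says that $\ell(\Gamma)\le2\Haus^1(\Gamma)$ for every compact connected $\Gamma$.

The \emph{$t$-components} of $E$ are the classes of the equivalence relation on $E$ generated by $d(x,y)\le t$. They are compact, finite in number, and at mutual distances greater than $t$. A $t$-component $K$ is \emph{merging} if $d(x,y)\le2t$ for some $x\in K$ and $y\in E\setminus K$. Let $n_E(k)$ be the number of $2^{-k}$-components, and $m_E(k)$ the number of merging ones. The next proof is a dyadic form of Kruskal's spanning tree algorithm.

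\begin{lemma}\label{l-gaps}
Every nonempty compact metric space $E$ satisfies
\[
\ell(E)\le2\Haus^1(E)+4\sum_{k\in\ZZ}m_E(k)2^{-k}\qquad\text{and}\qquad\sum_{k\ge0}n_E(k)2^{-k}\le2+2\ell(E).
\]
\end{lemma}

\begin{proof}
Place $E$ in a Banach space. Inside each $2^{1-k}$-component, link the $2^{-k}$-components into a tree by line segments of length at most $2^{1-k}$. This uses at most $m_E(k)$ segments, and none if $2^{-k}\ge\diam E$. Let $\Gamma$ be the union of $E$ and all the segments. Each neighborhood of $E$ contains all but finitely many segments, so $\Gamma$ is compact.

Suppose that $\Gamma$ is split into two disjoint compact sets. Each segment lies in one of the two. For large $k$, so does each $2^{-k}$-component. By downward induction on $k$, the same holds for all $k$. Hence $E$, and with it $\Gamma$, lies in one of the two sets. Thus $\Gamma$ is connected, and Wa\.zewski's theorem gives the first inequality.

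If $E$ is a 1-Lipschitz image of a compact set $S\subset[0,L]$, then $n_E(k)-1$ is at most the number of bounded complementary intervals of $S$ longer than $2^{-k}$. An interval of length $\lambda$ contributes at most $2\lambda$ to the second sum.
\end{proof}

The \emph{collar} of a $t$-component $K$ of a compact set $F\subset X$ is
\[
\collar(K)=\{y\in X:t/8\le\dist(y,K)<t/2\}.
\]
We call $K$ \emph{$c$-attached} if $\mu(\collar(K))\ge ct/50$.

\begin{lemma}\label{l-collar}
Let $F\subset X$ be compact and $c>0$. If $h(k)$ is the number of $c$-attached $2^{-k}$-components of $F$, then $\sum_{k\ge0}h(k)2^{-k}<\infty$.
\end{lemma}

\begin{proof}
The collars of distinct $t$-components are disjoint, and $\dist(\cdot,K)=\dist(\cdot,F)$ on $\collar(K)$. Therefore
\[
h(k)2^{-k}\le\frac{50}{c}\,\mu\big(\{y:2^{-k}/8\le\dist(y,F)\le2^{-k}/2\}\big).
\]
For large $k$ these sets lie in a fixed neighborhood $W$ of $F$ of finite measure. Apply \eqref{e-shell} to $\mu\res W$.
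\end{proof}

\subsection{Dyadic cubes and localization}\label{ss-cubes}
A \emph{grid} on a Borel set $S\subset X$ is a sequence of countable Borel partitions of $S$, indexed by $k\ge0$ and each refining the one before, with the following property. There is $0<a\le1$ such that each member $Q$ of the $k$-th partition contains a point $x_Q$ with
\begin{equation}\label{e-grid}
S\cap B(x_Q,a2^{-k})\subset Q\qquad\text{and}\qquad\diam Q\le2^{-k}=:\side Q.
\end{equation}
K\"aenm\"aki, Rajala, and Suomala \cite[Theorem 2.1]{KRS} proved that a grid exists whenever the balls of $S$ are totally bounded. (Take their scaling ratio to be $1/4$, then repeat and relabel generations.)

\begin{definition}\label{d-cubes}
A \emph{system of dyadic cubes for $\mu$} is the union $\Delta$ of grids on countably many disjoint Borel sets $S$ that cover $\{\lD(\mu,\cdot)>0\}$, where each $S$ satisfies at least one of the following:
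\begin{enumerate}
\item[(a)] $S$ is a doubling metric space;
\item[(b)] $\inf\{\mu(B(x,t))/t:x\in S,\ 0<t\le1\}>0$.
\end{enumerate}
We write $\Delta_k$ for the cubes of generation $k$. Cubes of different generations are regarded as distinct.
\end{definition}

If $X$ is doubling, a single grid on $X$ will do. To see that a system exists in general, cover $X$ by countably many balls $B(x_i,r_i)$ with $\mu(B(x_i,2r_i))<\infty$. The closed sets
\[
\{x\in B(x_i,r_i):\mu(B(x,t))\ge t/n\text{ for }0<t\le1\},\qquad i,n\ge1,
\]
cover $\{\lD(\mu,\cdot)>0\}$ and satisfy (b). They are totally bounded, since their separated subsets are finite. Make them disjoint and put a grid on each. From now on, $\Delta$ is any fixed system of dyadic cubes for $\mu$.

The next lemma is a form of \cite[Lemma 5.6]{BS2}, as corrected in \cite{BLZ}.

\begin{lemma}[localization]\label{l-localize}
Let $\sigma$ be a finite Borel measure on $X$. For $k\ge0$, let $\mathcal Q_k$ be a countable family of disjoint Borel sets, with each member of $\mathcal Q_{k+1}$ contained in a member of $\mathcal Q_k$. Let $b$ be a function from $\mathcal Q=\bigsqcup_k\mathcal Q_k$ to $[0,\infty)$. Suppose that $E$ is Borel, $\sigma(E)>0$, and $\sum_{Q\ni x}b(Q)/\sigma(Q)<\infty$ for all $x\in E$. Then there is a compact set $F\subset E$ such that
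\[
\sigma(F)>0\qquad\text{and}\qquad\sum_{Q\cap F\ne\emptyset}b(Q)<\infty.
\]
\end{lemma}

\begin{proof}
After shrinking $E$, we may assume that the sum is at most $M<\infty$ on $E$. Put $\eta=\sigma(E)/(2\sigma(X))$, and call $Q$ bad if $\sigma(E\cap Q)\le\eta\sigma(Q)$. The bad sets with no bad ancestor are disjoint, so the bad sets cover at most half of the mass of $E$. Choose a compact set $F$ of positive measure in the rest of $E$. Then
\[
\sum_{Q\cap F\ne\emptyset}b(Q)\le\frac1\eta\sum_{\sigma(Q)>0}b(Q)\frac{\sigma(E\cap Q)}{\sigma(Q)}\le\frac{M\sigma(E)}\eta.\qedhere
\]
\end{proof}

\section{Traveling salesman theorem in metric spaces}\label{s-tst}

\begin{definition}
An \emph{$\eta$-segment of radius $r$ at $x$} is a map $g$ from $[-r,r]$ to a metric space, not necessarily continuous, such that $g(0)=x$ and
\[
\big|d(g(s),g(t))-|s-t|\big|\le\eta\quad\text{for all }s,t\in[-r,r].
\]
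Write $N_\eta(g)=\{y:\dist(y,g([-r,r]))\le\eta\}$. For $x\in E$, let $\xi_E(x,r)$ be the infimum of all $\eps\in(0,1)$ for which some $\eps r$-segment $g$ of radius $r$ at $x$ takes values in $E$ and satisfies $E\cap B(x,r)\subset N_{\eps r}(g)$. If there is no such $\eps$, put $\xi_E(x,r)=1$.
\end{definition}

The main estimate of this section is the following. Its first part substitutes for the doubling property.

\begin{proposition}\label{p-flat}
Let $E$ be a compact metric space, let $\ell(E)<L<\infty$, and let $A\ge1$. For each integer $k$ with $2^{-k}\le L$, let $V_k\subset E$ be $2^{-k}$-separated.
\begin{enumerate}
\item There are sets $W_k\subset V_k$ with $\sum_k2^{-k}\#W_k\lesssim_AL$ such that $V_k\setminus W_k$ splits into at most $36A$ classes, in each of which all mutual distances exceed $A2^{-k}$.
\item For $0<\eps\le1/2$,
\[
\sum_k2^{-k}\,\#\{x\in V_k:\xi_E(x,A2^{-k})>\eps\}\lesssim_A\frac{\log(1/\eps)}{\eps}\,L.
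\]
\end{enumerate}
\end{proposition}

Taking $\eps=2^{-j}$ in (2) and summing, we obtain for every $p>1$
\begin{equation}\label{e-strong}
\sum_k\sum_{x\in V_k}\xi_E(x,A2^{-k})^p\,2^{-k}\lesssim_{A,p}L\sum_{j\ge1}j2^{j(1-p)}\lesssim_pL.
\end{equation}

\subsection{A telescoping lemma}
The next lemma is a quantitative version of the classical argument that bounds the upper density of Hausdorff measure.

\begin{lemma}\label{l-tele}
Let $Z$ be a pseudometric space with $\Haus^1(Z)<\infty$. Let $0<a<b$ and $\delta_k=a2^{-k}$. For each $k\in\ZZ$, let $\mathcal T_k$ be a finite family of subsets of $Z$ at mutual distances greater than $\delta_k$. Suppose that each $T\in\mathcal T_k$ satisfies $\diam T+2\delta_k\le b2^{-k}$ and
\[
e(T):=\Haus^1_{\delta_k}(T)-\diam T-2\delta_k\ge0.
\]
Then $\sum_k\sum_{T\in\mathcal T_k}e(T)\le\lceil\log_2(b/a)\rceil\,\Haus^1(Z)$.
\end{lemma}

\begin{proof}
Put $m=\lceil\log_2(b/a)\rceil$, and cover $Z$ by sets of diameter at most $\delta_k$. No set in the cover meets two members of $\mathcal T_k$. The sets that meet a given $T$ have diameters summing to at least $\Haus^1_{\delta_k}(T)$, while their union has diameter at most $\diam T+2\delta_k\le\delta_{k-m}$. For each $T$, replace these sets by their union. Taking the infimum over the original covers gives
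\[
\sum_{T\in\mathcal T_k}e(T)\le\Haus^1_{\delta_k}(Z)-\Haus^1_{\delta_{k-m}}(Z).
\]
The right side telescopes along each residue class modulo $m$.
\end{proof}

\subsection{Proof of Proposition \ref{p-flat}}\label{ss-flat}
Place $E$ in a Banach space and choose a 1-Lipschitz map $\gamma$ on $[0,L]$ whose image $\Gamma$ contains $E$. Note that $\Haus^1(\Gamma)\le L$.

\emph{Step 1: crowded points.} Write $r=2^{-k}$. Let $W_k$ consist of those $x\in V_k$ for which $B(x,Ar)$ contains more than $36A$ points of $V_k$. A greedy coloring splits $V_k\setminus W_k$ as required in (1).

Choose a maximal set $Y\subset W_k$ with mutual distances greater than $2Ar$. Assign each point of $V_k$ within distance $2Ar$ of $Y$ to a nearest point of $Y$, and let $G_y$ be the set of points assigned to $y$. The sets $G_y$ are disjoint and cover $W_k$. Also $G_y\supset V_k\cap B(y,Ar)$, so $\#G_y>36A$. Put
\[
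T_y=\bigcup_{x\in G_y}\Gamma\cap B(x,r/3),\qquad\delta_k=r/4.
\]
The balls $B(x,r/3)$ with $x\in V_k$ are at mutual distances at least $r/3$. Hence \eqref{e-conn} gives $\Haus^1_{\delta_k}(T_y)\ge(r/3)\#G_y$. Since $\diam T_y+2\delta_k\le6Ar$, we get $e(T_y)\ge(r/6)\#G_y$. Lemma \ref{l-tele} with $Z=\Gamma$ now proves (1).

\emph{Step 2: exceptional points.} We turn to (2). Write
\[
R=A2^{-k},\qquad\delta=\delta_k=\eps R/50\le R/100.
\]
By (1) with $10A$ in place of $A$, we may assume that mutual distances in $V_k$ exceed $10R$. At most two points of $V_k$ then lie within $2R$ of $\gamma(0)$ or $\gamma(L)$. Such points contribute at most $4L$ in total, and we discard them.

For each remaining $x\in V_k$, choose an interval $I_x=[u,v]$ such that
\[
x\in\gamma(I_x)\subset B(x,2R)\qquad\text{and}\qquad d(\gamma(u),x)=d(\gamma(v),x)=2R.
\]
Give $[0,L]$ the pseudometric $\rho(s,t)=\diam\gamma([s,t])$ for $s\le t$. Since $\rho(s,t)\le|s-t|$, this space has $\Haus^1$ measure at most $L$. The $\rho$-diameter of $I_x$ is $D:=\diam\gamma(I_x)\le4R$. For fixed $k$, the intervals $I_x$ are at mutual $\rho$-distances at least $6R$.

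Call $x$ \emph{exceptional} if at least one of the following holds:
\begin{enumerate}
\item[(E1)] $\Haus^1_\delta(I_x)>D+3\delta$, where $\Haus^1_\delta$ is computed with $\rho$;
\item[(E2)] $\Haus^1_\delta(\Gamma\cap B(x,2R))>4R+3\delta$;
\item[(E3)] $\dist(y,E)>2\delta$ for some $y\in\gamma(I_x)$.
\end{enumerate}
We claim that
\begin{equation}\label{e-exc}
\sum_k\delta_k\,\#\{x\in V_k:x\text{ is exceptional}\}\lesssim\log(1/\eps)\,L.
\end{equation}
For (E1) and (E2), apply Lemma \ref{l-tele} to $([0,L],\rho)$ and to $\Gamma$, respectively, with $a=\eps A/50$ and $b=5A$. In both cases $e(T)>\delta$. In case (E3), the set $\Gamma\cap B(y,\delta)$ has $\Haus^1$ measure at least $\delta$ and lies in $B(x,3R)\cap\{\delta\le\dist(\cdot,E)\le3R\}$. The balls $B(x,3R)$ are disjoint for fixed $k$, so \eqref{e-shell} with $\sigma=\Haus^1\res\Gamma$ completes the proof of \eqref{e-exc}.

It remains to show that $\xi_E(x,R)\le\eps$ if $x$ is not exceptional. Fix such a point.

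\emph{Step 3: the arc through $x$ is almost straight.} We claim that for $u\le t_1\le t_2\le v$,
\begin{equation}\label{e-poly}
d(\gamma(u),\gamma(t_1))+d(\gamma(t_1),\gamma(t_2))+d(\gamma(t_2),\gamma(v))\le D+9\delta.
\end{equation}
Cover $I_x$ by sets of $\rho$-diameter at most $\delta$. Let $[s,t]$ be one of the three subintervals, and put $\lambda=d(\gamma(s),\gamma(t))$. The function $\phi(w)=d(\gamma(s),\gamma(w))$ is 1-Lipschitz for $\rho$. It takes each value in $(\delta,\lambda-\delta)$ at some $w\in(s,t)$. Such a $w$ has $\rho$-distance greater than $\delta$ from $s$ and from $t$, so any covering set that contains $w$ lies in $(s,t)$. Thus the covering sets contained in $(s,t)$ have diameters summing to at least $\lambda-2\delta$. Adding over the three subintervals bounds the left side of \eqref{e-poly} by $\Haus^1_\delta(I_x)+6\delta$. Since (E1) fails, the claim follows.

Taking $t_1=t_2$ with $\gamma(t_1)=x$ in \eqref{e-poly} gives $D\ge4R-9\delta$. Taking $t_1,t_2$ with $d(\gamma(t_1),\gamma(t_2))=D$ shows that the two outer terms sum to at most $9\delta$, and hence $d(\gamma(u),\gamma(v))\ge D-9\delta$.

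Define the 1-Lipschitz function $f(y)=d(\gamma(u),y)-2R$. For $u\le t_1\le t_2\le v$, the triangle inequality and \eqref{e-poly} give
\begin{align*}
f(\gamma(t_2))-f(\gamma(t_1))&\ge d(\gamma(u),\gamma(v))-d(\gamma(t_2),\gamma(v))-d(\gamma(u),\gamma(t_1))\\
&\ge d(\gamma(t_1),\gamma(t_2))-18\delta.
\end{align*}
So $f$ changes distances on $\gamma(I_x)$ by at most $18\delta$. Moreover $f(\gamma(u))=-2R$, $f(x)=0$, and $f(\gamma(v))\ge2R-18\delta\ge R$. For each $t\in[-R,R]$, choose $h(t)\in\gamma(I_x)$ with $f(h(t))=t$. As (E3) fails, we can also choose $g(t)\in E$ within $2\delta$ of $h(t)$. We take $g(0)=h(0)=x$. Then $g$ is a $22\delta$-segment of radius $R$ at $x$.

\emph{Step 4: there is no second arc.} Let $y\in E\cap B(x,R)$, and suppose that $\dist(y,\gamma(I_x))>15\delta$. Then $\gamma(I_x)$ and $\Gamma\cap B(y,13\delta)$ are subsets of $B(x,2R)$ at distance greater than $\delta$. By \eqref{e-conn},
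\[
\Haus^1_\delta(\Gamma\cap B(x,2R))\ge D+13\delta\ge4R+4\delta,
\]
which is impossible because (E2) fails. So some $z\in\gamma(I_x)$ satisfies $d(y,z)\le15\delta$. Put $t=f(y)\in[-R,R]$. Then $|f(z)-t|\le15\delta$, so $d(z,h(t))\le33\delta$ and $d(y,g(t))\le50\delta=\eps R$. Hence $\xi_E(x,R)\le\eps$. \qed

\begin{proof}[Proof of Corollary \ref{c-DS}]
We may assume that $L=3\Haus^1(\Gamma)$ is positive. If three points lie within $\eps r$ of values of an $\eps r$-segment, their mutual distances differ by at most $3\eps r$ from those of three real numbers. It follows that $\beta^\Gamma_\infty(x,r)^2\le9\,\xi_\Gamma(x,r)$. So \eqref{e-strong} with $p=q/2$ handles the scales $2^{-k}\le L$. At each larger scale, $\#V_k\le1$ and $\beta^\Gamma_\infty(x,A2^{-k})^2\le2^kL$. Because $q>2$, these scales contribute $\lesssim_qL$.
\end{proof}

\subsection{Proof of Theorem \ref{t-tst}}
This subsection is not used in later sections. We first define $\tau_k$.

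Say that $z$ is \emph{between} $a$ and $b$ if $\max\{d(a,z),d(z,b)\}<d(a,b)$. Distinct points $a,b\in X_k$ are \emph{neighbors in $X_k$} if $d(a,b)\le3\cdot2^{-k}$ and no point of $X_k$ is between them. The \emph{route} from $a$ to $b$ is the list $a=z_0,z_1,\dots,z_n=b$ consisting of $a$, $b$, and the points of $X_{k+1}$ between them, in order of distance from $a$. Ties are broken arbitrarily. Put
\[
\partial_k(a,b)=\sum_{i=1}^nd(z_{i-1},z_i)-d(a,b),\qquad\tau_k(a)=\min\Big\{1,\ 2^k\sum_b\partial_k(a,b)\Big\},
\]
where $b$ runs over the neighbors of $a$ in $X_k$.

In this proof, constants may depend on $A$ and $p$. Call $a$ \emph{flat in $X_k$} if $a\in X_k$ and $\xi_E(a,A2^{-k})<1/(300A)$. Let $\nu_k$ be the number of points of $X_k$ that are not flat, so that $\sum_k\nu_k2^{-k}\lesssim\Sigma_\xi$. We shall show that
\begin{equation}\label{e-cycle}
\ell(E)\lesssim\Haus^1(E)+\Sigma_\xi\lesssim\Sigma_\tau+\Sigma_\xi\lesssim\ell(E).
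\end{equation}

\emph{Step 1: gaps.} Write $r=2^{-k}$. If $a$ is flat in $X_k$, there is an $(r/300)$-segment $g$ in $E$ of radius $Ar$ at $a$ such that each point of $E\cap B(a,Ar)$ is within $r/300$ of a value of $g$. In particular, $E\cap B(a,Ar)$ lies in a single $r$-component.

Let $K$ be a merging $r$-component, so that $k\ge k_0$. Take $x\in K$ and $y\in E\setminus K$ with $d(x,y)\le2r$. A point of $X_k$ within $r$ of $x$ belongs to $K$ and is within $3r$ of $y$, so it is not flat. Hence $m_E(k)\le\nu_k$, and Lemma \ref{l-gaps} gives the first inequality in \eqref{e-cycle}.

\emph{Step 2: order near a flat point.} Let $a$ and $g$ be as in Step 1. For $y\in E\cap B(a,Ar)$, choose $f(y)$ with $d(y,g(f(y)))\le r/300$, taking $f(a)=0$. Then $f$ changes distances by at most $r/100$. Its values on $X_{k+1}\cap B(a,Ar)$ are therefore at least $0.49r$ apart. It follows that, on this set, $z$ is between $y$ and $y'$ exactly when $f(z)$ lies strictly between $f(y)$ and $f(y')$.

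Let $j\ge k_0$ with $|j-k|\le1$. If $|t|\le10r$, a point $z\in X_j$ nearest to $g(t)$ satisfies $|f(z)-t|<2^{-j}+r/50<1.05\cdot2^{-j}$. So each open interval of length $2.1\cdot2^{-j}$ in $[-10r,10r]$ contains a value of $f$ on $X_j$. Consequently:
\begin{itemize}
\item[$(*)$] each point of $X_j\cap B(a,5r)$ has exactly two neighbors in $X_j$, namely its predecessor and its successor in $X_j\cap B(a,Ar)$ in the order given by $f$.
\end{itemize}

\emph{Step 3: comparing generations.} Let $\mathcal E_k$ be the set of ordered pairs $(a,b)$ of neighbors in $X_k$ with $a$ flat, and put $\Lambda_k=\sum_{(a,b)\in\mathcal E_k}d(a,b)$. By $(*)$,
\begin{equation}\label{e-Lambda}
2(\#X_k-\nu_k)2^{-k}\le\Lambda_k\le6\cdot2^{-k}\#X_k.
\end{equation}
If $(a,b)\in\mathcal E_k$, the route from $a$ to $b$ is a run of consecutive points of $X_{k+1}$, with $n\le4$. Hence $\partial_k(a,b)\le r/20$, and the truncation in $\tau_k(a)$ has no effect. Call the pairs $(z_{i-1},z_i)$ on this route the \emph{children} of $(a,b)$. By $(*)$, they are pairs of neighbors in $X_{k+1}$.

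A child has only one parent. Indeed, suppose that a child $(z,z')$ of $(a,b)$ is also a child of $(a',b')$. Then $a',b'\in B(a,6r)$. In the order near $a$, they are consecutive points of $X_k$ that enclose $z$ and $z'$ with the same orientation. So $(a',b')=(a,b)$. The children therefore have total length
\[
\Lambda_k+2^{-k}\sum_{a\text{ flat in }X_k}\tau_k(a).
\]

We compare the set of children with $\mathcal E_{k+1}$. If a child $(z,z')$ is not in $\mathcal E_{k+1}$, then $z$ is not flat in $X_{k+1}$. By $(*)$, $z$ has only two neighbors. So there are at most $2\nu_{k+1}$ such children.

Conversely, suppose that $(z,z')\in\mathcal E_{k+1}$ is not a child. Apply Step 2 at $z$, with $k+1$ in place of $k$, and orient $f$ so that $f(z')>0$. Let $a$ be the last point of $X_k$ with $f(a)\le0$, and let $b$ be its successor in $X_k$. Then $d(a,z)\le5r/2$, the points $a$ and $b$ are neighbors in $X_k$, and $(z,z')$ is a step of the route from $a$ to $b$. Thus $a$ is not flat in $X_k$. The flat points $z$ that lead to a given $a$ lie within $5r$ of any one of them, so by Step 2 there are at most $21$ of them. Hence there are at most $42\nu_k$ such pairs $(z,z')$.

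Each pair just counted has length at most $3r/2$, and $\tau_k\le1$. We conclude that
\begin{equation}\label{e-balance}
\Big|\Lambda_{k+1}-\Lambda_k-2^{-k}\sum_{a\in X_k}\tau_k(a)\Big|\lesssim2^{-k}(\nu_k+\nu_{k+1}).
\end{equation}

\emph{Step 4: summation.} Since $\diam E<2\cdot2^{-k_0}$, no point of $X_{k_0}$ is flat, and $\Lambda_{k_0}=0$. By \eqref{e-Lambda} and \eqref{e-balance},
\[
\Haus^1(E)\le2\sup_k2^{-k}\#X_k\lesssim\sup_k\Lambda_k+\Sigma_\xi\lesssim\Sigma_\tau+\Sigma_\xi.
\]
This gives the second inequality in \eqref{e-cycle}. For the third, \eqref{e-strong} gives $\Sigma_\xi\lesssim\ell(E)$. Also $2^{-k}\#X_k\le2^{-k}+\ell(E)\le2\ell(E)$ for $k\ge k_0$. Using \eqref{e-balance} and \eqref{e-Lambda} again, we get $\Sigma_\tau\lesssim\sup_k\Lambda_k+\Sigma_\xi\lesssim\ell(E)$. \qed

\section{Bilateral \texorpdfstring{$\beta$}{beta} numbers for measures}\label{s-beta}

\begin{definition}\label{d-beta}
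Let $c>0$, $Q\in\Delta$, and $r=4\side Q$. Define $\beta_c(\mu,Q)$ to be the infimum of all $\eps\in(0,1)$ for which there are a point $x\in Q$ and an $\eps r$-segment $g$ in $X$ of radius $r$ at $x$ such that
\begin{gather}
\mu\big(B(x,r)\setminus N_{\eps r}(g)\big)\le c\,\eps r,\label{e-off}\\
\mu\big(B(g(t),\eps r)\big)\ge c\,\eps r\quad\text{for all }t\in[-r,r].\label{e-on}
\end{gather}
If there is no such $\eps$, put $\beta_c(\mu,Q)=1$.
\end{definition}

This number depends only on the metric and the measure within distance $12\side Q$ of $Q$. Masses are compared with the fixed density $c$, and never with the mass of another ball. That is why no doubling condition on $\mu$ is needed.

The first lemma says that, where $\beta_c$ is small, a gap in a thick set must be filled with mass.

\begin{lemma}\label{l-attach}
Let $F$ be $c$-thick, let $t=2^{-k}\le t_F$, and let $K$ be a $t$-component of $F$. Suppose that $x\in K$, $y\in F\setminus K$, and $d(x,y)\le2t$. If $x\in Q\in\Delta_k$ and $\beta_c(\mu,Q)<1/100$, then $K$ is $c$-attached.
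\end{lemma}

\begin{proof}
Take $\eps<1/100$, a point $x_0\in Q$, and a segment $g$ as in Definition \ref{d-beta}. Put $\eta=4\eps t<t/25$. The balls $B(x,\eta)$ and $B(y,\eta)$ lie in $B(x_0,4t)$ and have measure at least $2c\eta$. By \eqref{e-off}, both meet $N_\eta(g)$. So $x$ and $y$ are each within $3\eta$ of a value of $g$.

The function $\phi(s)=\dist(g(s),K)$ thus takes a value at most $3\eta$ and a value at least $t-3\eta$. It changes by at most $2\eta$ when $s$ changes by at most $\eta$. Therefore each number in $[t/4,3t/8]$ is within $\eta$ of a value of $\phi$. For each integer $0\le j\le t/(40\eta)$, choose $s_j$ with $|\phi(s_j)-t/4-5\eta j|\le\eta$. On $B(g(s_j),\eta)$, the distance to $K$ is within $2\eta$ of $t/4+5\eta j$. So these balls are disjoint and lie in $\collar(K)$. By \eqref{e-on}, $\mu(\collar(K))\ge ct/40$.
\end{proof}

The second lemma bounds $\beta_c$ by the flatness of a thick set and the mass away from it.

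\begin{lemma}\label{l-compare}
Let $F$ be $c$-thick, let $Q\in\Delta$ with $r=4\side Q\le t_F$, let $z\in Q\cap F$, and let $0<\eps<1$. If
\[
\xi_F(z,2r)<\eps/20\qquad\text{and}\qquad\mu\big(\{y\in B(z,r):\dist(y,F)>\eps r/10\}\big)\le c\,\eps r,
\]
then $\beta_c(\mu,Q)\le\eps$.
\end{lemma}

\begin{proof}
Put $\eta=\eps r/10$. There is an $\eta$-segment $g$ in $F$ of radius $2r$ at $z$ such that each point of $F\cap B(z,2r)$ is within $\eta$ of a value of $g$. The restriction of $g$ to $[-r,r]$ satisfies \eqref{e-on}, because $F$ is $c$-thick.

If $y\in B(z,r)$ and $\dist(y,F)\le\eta$, then $d(y,g(t))\le2\eta$ for some $t$, and necessarily $|t|\le r+3\eta$. The point $t'$ of $[-r,r]$ nearest to $t$ satisfies $d(y,g(t'))\le6\eta\le\eps r$. So the restriction also satisfies \eqref{e-off}.
\end{proof}

\section{Finiteness of the Jones function implies rectifiability}\label{s-suff}

\begin{theorem}\label{t-suff}
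For every $c>0$, the restriction of $\mu$ to the set
\[
R_c=\Bigg\{x\in X:\lD(\mu,x)>c\text{ and }\sum_{\substack{Q\in\Delta,\ x\in Q\\ \beta_c(\mu,Q)\ge1/100}}\frac{\side Q}{\mu(Q)}<\infty\Bigg\}
\]
is 1-rectifiable.
\end{theorem}

\begin{proof}
By Lemma \ref{l-thick}(1), it suffices to find a fragment of positive measure inside a given $c$-thick set $E\subset R_c$ of positive measure. Let $W$ be an open neighborhood of $E$ of finite measure. Put $b(Q)=\side Q$ if $Q\subset W$ and $\beta_c(\mu,Q)\ge1/100$, and put $b(Q)=0$ otherwise. Lemma \ref{l-localize}, applied to $\mu\res W$, gives a compact set $F\subset E$ with $\mu(F)>0$ and
\begin{equation}\label{e-bsum}
\sum_{Q\cap F\ne\emptyset}b(Q)<\infty.
\end{equation}
The set $F$ is $c$-thick, so $\Haus^1(F)<\infty$ by Lemma \ref{l-thick}(2).

Let $k\ge0$ be so large that $2^{-k}\le t_F$ and each cube of $\Delta_k$ that meets $F$ lies in $W$. In each merging $2^{-k}$-component $K$ of $F$, choose a point within $2^{1-k}$ of $F\setminus K$, and let $Q_K\in\Delta_k$ contain that point. Since $\diam Q_K\le2^{-k}$, distinct components receive distinct cubes. By Lemma \ref{l-attach}, either $K$ is $c$-attached or $b(Q_K)=2^{-k}$. In the notation of Lemma \ref{l-collar}, this gives
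\[
m_F(k)2^{-k}\le h(k)2^{-k}+\sum_{Q\in\Delta_k,\ Q\cap F\ne\emptyset}b(Q).
\]
The right side is summable by Lemma \ref{l-collar} and \eqref{e-bsum}. Among the remaining $k\in\ZZ$, only finitely many have $m_F(k)\ne0$. Lemma \ref{l-gaps} now shows that $F$ is a fragment.
\end{proof}

\section{The Jones function is finite on fragments}\label{s-necc}

\begin{theorem}\label{t-necc}
Let $c>0$ and $p>1$, and let $\Gamma\subset X$ be a fragment. Then $J_{p,c}(\mu,x)<\infty$ at $\mu$-a.e.\ $x\in\Gamma$ with $\lD(\mu,x)>c$.
\end{theorem}

The theorem follows from an estimate for sums over cubes.

\begin{lemma}\label{l-necc}
Let $F$ be a $c$-thick fragment contained in one of the sets $S$ of Definition \ref{d-cubes}, and let $p>1$. Then, for some $k_1\ge0$,
\[
\sum_{k\ge k_1}\ \sum_{Q\in\Delta_k,\ Q\cap F\ne\emptyset}\beta_c(\mu,Q)^p\side Q<\infty.
\]
\end{lemma}

\begin{proof}
Fix $L>\max\{1,\ell(F)\}$. Choose $k_1\ge0$ so that $4\cdot2^{-k_1}\le t_F$ and the set $W=\{\dist(\cdot,F)\le4\cdot2^{-k_1}\}$ has finite measure. We consider only cubes of generation $k\ge k_1$ that meet $F$. They all belong to the grid on $S$. We may take the constant in \eqref{e-grid} to be $a=2^{-n}$ for an integer $n\ge0$. Centers of distinct cubes of generation $k$ are more than $a2^{-k}$ apart.

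\emph{Step 1: separating the cubes.} We claim that, after discarding cubes whose side lengths have a finite sum, we can choose points $z_Q\in Q\cap F$ and divide the cubes into finitely many classes so that
\begin{equation}\label{e-sep}
d(z_Q,z_{Q'})>8\cdot2^{-k}\quad\text{for distinct }Q,Q'\in\Delta_k\text{ in the same class}.
\end{equation}

If $S$ is doubling, choose the points $z_Q$ arbitrarily. If $d(z_Q,z_{Q'})\le8\cdot2^{-k}$, then $d(x_Q,x_{Q'})\le10\cdot2^{-k}$. For a given $Q$, this holds for a bounded number of cubes $Q'$, so a greedy coloring proves the claim.

Otherwise $S$ satisfies condition (b). Discard each $Q\in\Delta_k$ with $\dist(x_Q,F)>a2^{-k}/4$. For these cubes, the balls $B(x_Q,a2^{-k}/8)$ are disjoint, have measure at least a fixed multiple of $2^{-k}$, and lie in
\[
\{a2^{-k}/8\le\dist(\cdot,F)\le2\cdot2^{-k}\}\subset W.
\]
By \eqref{e-shell}, the discarded side lengths have a finite sum. For each remaining cube, choose $z_Q\in F$ within $a2^{-k}/4$ of $x_Q$. Then $z_Q\in Q$ by \eqref{e-grid}, and the points $z_Q$ of generation $k$ form a $2^{-(k+n+1)}$-separated set. Apply Proposition \ref{p-flat}(1) to $F$, with this set as $V_{k+n+1}$ and with $A=2^{n+4}$. This proves the claim.

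\emph{Step 2: summing over one class.} Since $\beta_c\le1$, it suffices to treat one class. Let $0<\eps\le1/2$, and write $r=4\side Q$. By Lemma \ref{l-compare}, each cube of the class with $\beta_c(\mu,Q)>\eps$ satisfies
\[
\xi_F(z_Q,2r)>\eps/40\qquad\text{or}\qquad\mu\big(B(z_Q,r)\cap\{\eps r/10\le\dist(\cdot,F)\le r\}\big)>c\,\eps r.
\]
Cubes of the first kind are controlled by Proposition \ref{p-flat}(2) with $A=8$. By \eqref{e-sep}, the balls $B(z_Q,r)$ of one generation are disjoint, so cubes of the second kind are controlled by \eqref{e-shell}. Summing over the class, we obtain
\[
\sum_{\beta_c(\mu,Q)>\eps}\side Q\lesssim\frac{\log(1/\eps)}\eps\Big(L+\frac{\mu(W)}c\Big).
\]
Take $\eps=2^{-j}$ and sum over $j$, as in \eqref{e-strong}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-necc}]
Suppose that the conclusion fails. By Lemma \ref{l-thick}(1), there is a $c$-thick set $F\subset\Gamma$ of positive measure, contained in one of the sets $S$, on which $J_{p,c}(\mu,\cdot)=\infty$. As a compact subset of a fragment, $F$ is a fragment. By Lemma \ref{l-necc},
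\[
\int_F\sum_{k\ge k_1}\sum_{Q\in\Delta_k}\beta_c(\mu,Q)^p\side Q\,\frac{\chi_Q}{\mu(Q)}\,d\mu\le\sum_{k\ge k_1}\sum_{\substack{Q\in\Delta_k\\ Q\cap F\ne\emptyset}}\beta_c(\mu,Q)^p\side Q<\infty.
\]
The generations $k<k_1$ contribute a finite amount almost everywhere, because almost every point lies in no cube of measure zero. So $J_{p,c}(\mu,\cdot)<\infty$ almost everywhere on $F$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t-main}}\label{s-proof}

\subsection{Exponents greater than one}
Let $p>1$, and let $R$ be the Borel set in \eqref{e-rect}. Each $x\in R$ belongs to $R_{c(x)}$, and $c(x)$ takes countably many values. So $\mu\res R$ is 1-rectifiable by Theorem \ref{t-suff}.

Let $\Gamma$ be a fragment. By Lemma \ref{l-thick}(3), almost every point of $\Gamma$ has positive lower density. By Theorem \ref{t-necc} with $c=1,\frac12,\frac14,\dots$, almost every such point has $J_p(\mu,x)<\infty$. Hence $\mu(\Gamma\setminus R)=0$, and $\mu\res(X\setminus R)$ is purely 1-unrectifiable. Uniqueness of the splitting gives \eqref{e-rect} and \eqref{e-pu}.

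\subsection{Exponents at most one}
Since $J_p\ge J_1$ for $p\le1$, it is enough to find a nonzero finite measure on $\RR$ with $J_1=\infty$ almost everywhere. Such a measure is automatically 1-rectifiable. The example exploits the familiar logarithmic divergence of the Marcinkiewicz integral at its endpoint.

Choose integers $b_j\ge2$ with $2^{b_j}\sim j\log^2(j+1)$, so that
\[
\sum_j2^{-b_j}<\infty\qquad\text{and}\qquad\sum_jb_j2^{-b_j}=\infty.
\]
Put $N_j=b_1+\dots+b_j$ and $N_0=0$. Cut the binary expansion of $x\in[0,1)$ into consecutive blocks of lengths $b_1,b_2,\dots$, and let $u_j(x)$ be the integer that the $j$-th block represents. Let $\mu$ be Lebesgue measure restricted to the set where all $u_j$ are nonzero. Its mass is $\prod_j(1-2^{-b_j})>0$. Under the normalized measure, the $u_j$ are independent and uniformly distributed on $\{1,\dots,2^{b_j}-1\}$. The variables $1/u_j$ are bounded, and their means are $\gtrsim b_j2^{-b_j}$. Hence $\sum_j1/u_j=\infty$ at $\mu$-a.e.\ point.

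Fix such a point $x$ with $\lD(\mu,x)>0$, fix $j$, and put $\lambda=2^{-N_j}$. The numbers that share their first $j-1$ blocks with $x$ and have zero $j$-th block form a $\mu$-null interval of length $\lambda$. Its midpoint $w$ satisfies $|w-x|\le(u_j+1)\lambda$. Let $k$ be the largest integer with $2^{-k}\ge(u_j+1)\lambda$. Then $N_{j-1}\le k<N_j$, and $r:=4\cdot2^{-k}<16u_j\lambda$. Let $Q\in\Delta_k$ contain $x$.

Suppose that $g$ is an $\eta$-segment of radius $r$ at a point $x_0\in Q$, and that $g$ satisfies \eqref{e-on} with $\eps r=\eta$. Put $t=|w-x_0|\le r$. Each of $g(t)$ and $g(-t)$ is within $\eta$ of $w$ or of $2x_0-w$. If both are within $\eta$ of the latter point, then $2t-\eta\le2\eta$, so $g(0)$ is within $2\eta$ of $w$. In every case, some value of $g$ is within $2\eta$ of $w$. By \eqref{e-on}, $\mu(B(w,3\eta))>0$, and therefore $3\eta>\lambda/2$.

It follows that $\beta_c(\mu,Q)\ge1/(96u_j)$ for every $c>0$. Also $\mu(Q)\le\side Q$, and different $j$ give different generations $k$. Hence $J_1(\mu,x)\ge\sum_j1/(96u_j)=\infty$, whichever system of cubes is used. This finishes the proof of Theorem \ref{t-main}. \qed

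\subsection{Curves in spaces that are not quasiconvex}
Let $d^*(x,y)\in[0,\infty]$ be the infimum of the lengths of paths in $X$ from $x$ to $y$. Then $d^*\ge d$, and a map on an interval is $L$-Lipschitz for $d$ exactly when it is $L$-Lipschitz for $d^*$. The $L$-Lipschitz paths that start at $x$ form a closed subset of the Polish space $C([0,1],X)$. Evaluating at $1$ and taking a union over rational $L<r$, we see that the open $d^*$-ball of radius $r$ about $x$ is analytic. It is thus measurable for the completion of $\mu$, which we also denote by $\mu$.

Let $Y$ be the set of points at which all open $d^*$-balls have positive measure. Divide $Y$ into classes $Y_j$ of points at finite $d^*$-distance from one another.

\begin{proposition}\label{p-curves}
There are countably many classes. Each $(Y_j,d^*)$ is a complete separable metric space, on which $\mu$ induces a locally finite Borel measure $\mu_j$. For $p>1$, put
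\[
R^*=\bigcup_j\{x\in Y_j:\lD(\mu_j,x)>0\text{ and }J_p(\mu_j,x)<\infty\},
\]
where both functions are computed in $(Y_j,d^*)$. Then $\mu\res R^*$ is carried by countably many rectifiable curves in $X$, and $\mu(\Gamma\setminus R^*)=0$ for every rectifiable curve $\Gamma$ in $X$.
\end{proposition}

\begin{proof}
The set $Y$ is $d^*$-closed. Since $\mu$ is $\sigma$-finite, the $d^*$-separated subsets of $Y$ are countable. So $Y$ has a countable $d^*$-dense subset, and there are countably many classes. It also follows that $Y$ is a countable intersection of countable unions of open $d^*$-balls, and that all $d^*$-Borel subsets of $Y$ are $\mu$-measurable. The measures $\mu_j$ are locally finite because $d^*\ge d$.

A $d^*$-Cauchy sequence has a subsequence whose consecutive terms are joined by paths of summable length. As $X$ is complete, the concatenation of these paths has an endpoint, which is the $d^*$-limit of the sequence. Each $Y_j$ is $d^*$-closed, so it is complete.

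Filling in gaps with almost shortest paths shows that each fragment in $(Y_j,d^*)$ lies in a rectifiable curve in $X$. Conversely, let $\Gamma$ be a rectifiable curve in $X$. Each nonempty set $\Gamma\cap Y_j$ is a fragment in $(Y_j,d^*)$. Since $\Gamma$ is $d^*$-compact, $\Gamma\setminus Y$ is covered by countably many $d^*$-balls of measure zero. Now apply Theorem \ref{t-main} to each $\mu_j$.
\end{proof}

\section{Clusters of heavy balls}\label{s-cluster}

Fix $c>0$. For $k\ge0$, let $\mathcal C_k$ be the family of nonempty clusters $C_c(x,2^{-k})$. These sets are open, disjoint, and of positive measure, so $\mathcal C_k$ is countable. Each member of $\mathcal C_{k+1}$ lies in a member of $\mathcal C_k$. Since $C_c(x,r)$ increases with $r$, the integral in Theorem \ref{t-cluster} is finite exactly when the Borel function
\[
I(x)=\sum_{k\ge0}\frac{2^{-k}}{\mu(C_c(x,2^{-k}))}
\]
is finite. If $\lD(\mu,x)>c$, then $x$ lies in a member of each $\mathcal C_k$, so each term of $I(x)$ is finite.

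\begin{proof}[Proof of Theorem \ref{t-cluster}]
\emph{Necessity.} Let $F$ be a $c$-thick fragment. If $2^{-k}\le t_F$, each ball $U(x,2^{-k})$ with $x\in F$ is $c$-heavy. So each $2^{-k-1}$-component of $F$ lies in a single member of $\mathcal C_k$, and
\[
\int_F\frac{d\mu(x)}{\mu(C_c(x,2^{-k}))}\le n_F(k+1).
\]
By Lemma \ref{l-gaps}, $I<\infty$ almost everywhere on $F$. By Lemma \ref{l-thick}(1), it follows that $I(x)<\infty$ at $\mu_\rect$-a.e.\ $x$ with $\lD(\mu,x)>c$.

\emph{Sufficiency.} Let $E$ be a $c$-thick set of positive measure on which $I<\infty$. It suffices to find a fragment of positive measure in $E$. Let $W$ be an open neighborhood of $E$ of finite measure. For $C\in\mathcal C_k$, put $b(C)=2^{-k}$ if $C\subset W$, and $b(C)=0$ otherwise. Lemma \ref{l-localize}, applied to $\mu\res W$, gives a compact set $F\subset E$ with $\mu(F)>0$ and $\sum_{C\cap F\ne\emptyset}b(C)<\infty$.

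Let $t=2^{-k}\le1$ be so small that the $t$-neighborhood of $F$ lies in $W$. For each $t$-component $K$ of $F$, choose $x\in K$, and put $C_K=C_c(x,t/32)\in\mathcal C_{k+5}$ and $\phi=\dist(\cdot,K)$. There are two cases.

\emph{Case 1: $\phi<t/2$ on $C_K$.} Then $b(C_K)=t/32$, and $C_K$ meets no other $t$-component of $F$.

\emph{Case 2: $\phi\ge t/2$ somewhere on $C_K$.} Then a finite chain of $c$-heavy balls $U(y_i,t_i)$ with $t_i\le t/32$ leads from $x$ to such a point. The function $\phi$ maps $U(y_i,t_i)$ into the interval $(\phi(y_i)-t_i,\phi(y_i)+t_i)$. Consecutive intervals intersect, so together they cover $[0,t/2]$. By the finite Vitali covering lemma, among the intervals that meet $[t/4,3t/8]$ there is a disjoint subfamily of total length at least $t/24$. The corresponding balls are disjoint, lie in $\collar(K)$, and have total measure at least $ct/48$. Thus $K$ is $c$-attached.

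In the notation of Lemma \ref{l-collar}, the two cases give
\[
m_F(k)2^{-k}\le n_F(k)2^{-k}\le h(k)2^{-k}+32\sum_{C\in\mathcal C_{k+5},\ C\cap F\ne\emptyset}b(C)
\]
for all large $k$. The right side is summable, and $\Haus^1(F)<\infty$ by Lemma \ref{l-thick}(2). By Lemma \ref{l-gaps}, $F$ is a fragment.
\end{proof}

\end{document}
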